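\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Vector-valued obstacle problems]{Regular points and corners of the free boundary in vector-valued obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

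\begin{document}

\begin{abstract}
We study the free boundary of maps minimising
$$\int_D \big(|\nabla \bu|^2+2H(\bu)-2\bff\cdot\bu\big)\,dx,$$
where $H$ is a uniformly convex norm on $\R^m$, not necessarily smooth or symmetric. We prove that the free boundary is a $C^{1,\alpha}$-surface near every point where the coincidence set has positive lower density, except for a countably $(n-2)$-rectifiable set of such points.

In the scalar problem the exceptional set is empty and the surface is smooth for smooth data. Both facts fail for systems. For $d_i\Delta u_i=u_i/|\bu|$, Caffarelli's alternative between regular points and points of density zero holds if and only if all the $d_i$ are equal. It is also destroyed by any small constant force. Moreover, the best H\"older exponent of the normal at regular points tends to zero as the ratio of two diffusion coefficients grows.

The main tool is a monotonicity formula for Gram determinants of directional derivatives.
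\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $D\subset\R^n$ be open, $n\ge2$, and let $m\ge1$. We consider minimisers $\bu:D\to\R^m$ of
$$\int_D \big(|\nabla \bu|^2+2H(\bu)-2\bff\cdot\bu\big)\,dx,$$
or equivalently solutions of
\begin{equation}\label{system}
\Delta\bu+\bff\in\partial H(\bu)\quad\text{a.e. in }D.
\end{equation}
Here $H:\R^m\to\R$ is convex and positively homogeneous of degree one, and $\bff$ is Lipschitz. We assume that for some $\lambda,\theta>0$
\begin{align}
&H(\bp)-\bff(x)\cdot\bp\ge\lambda|\bp|\quad\text{for all }x\text{ and }\bp,\label{H1}\\
&\bp\mapsto H(\bp)-\theta|\bp|\ \text{ is convex}.\label{H2}
\end{align}
The first condition is the usual non-degeneracy of the obstacle. The second is what we mean by uniform convexity.

For $m=1$ this is the two-phase membrane problem, whose non-negative solutions solve the classical obstacle problem. Two theorems govern the latter. By Caffarelli's alternative \cite{C77,C98}, at each free boundary point either the coincidence set has density zero, or the free boundary is locally a $C^{1,\alpha}$-surface. By Kinderlehrer and Nirenberg \cite{KN}, this surface is analytic when the data are. We ask what remains of these theorems when $m\ge2$.

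The basic vector-valued example is the cooperative system
\begin{equation}\label{asuw}
\Delta\bu=\frac{\bu}{|\bu|}\chi_{\{|\bu|>0\}}
\end{equation}
of Andersson, Shahgholian, Uraltseva and Weiss \cite{ASUW}, which describes equilibria of reacting species. If the species diffuse at different rates $d_i>0$, it becomes
\begin{equation}\label{diff}
d_i\Delta u_i=\frac{u_i}{|\bu|}\chi_{\{|\bu|>0\}},\qquad i=1,\dots,m.
\end{equation}
In the unknowns $\sqrt{d_i}\,u_i$ this is \eqref{system} with $H(\bp)=(\sum p_i^2/d_i)^{1/2}$ and $\bff=0$. A second example is
\begin{equation}\label{force}
\Delta\bu=\Big(\frac{\bu}{|\bu|}-\bff\Big)\chi_{\{|\bu|>0\}},\qquad |\bff|<1.
\end{equation}
It arises from \eqref{asuw} when the zero obstacle is replaced by one with Laplacian $\bff$. It is also a simplified form of models for sliding with dry friction, such as \cite{Sch}.

For \eqref{asuw} it is proved in \cite{ASUW}, by an epiperimetric inequality in the spirit of Weiss \cite{W}, that the free boundary is $C^{1,\alpha}$ near points with a half-space blow-up. Fotouhi and Koch \cite{FK} showed that it is analytic there. The $C^{1,\alpha}$ result has been extended to sublinear and other semilinear systems \cite{FSW,DZ} and to almost minimisers \cite{DJS}. Recently Du, Tang and Wang \cite{DTW} proved that solutions of \eqref{asuw} are $C^{1,1}$. The free boundary results in these papers concern flat points. They do not say what happens at a general point of positive density.

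The argument of \cite{ASUW} uses that the half-space solutions form one orbit of the rotation groups, and that they have the least energy among all blow-ups. Both properties are lost in \eqref{diff} and \eqref{force}. Nor is there a comparison principle, and it is pointed out in \cite{ASUW} that no analogue of the Alt--Caffarelli--Friedman formula \cite{ACF} is at hand.

\subsection{Main results and plan of the paper}
Our main result is Theorem \ref{main}. For every solution of \eqref{system} it gives the following description, with $\delta,\alpha>0$ depending only on $n,m,H,\lambda$.
\begin{enumerate}
\item Near each free boundary point where $\{\bu=0\}$ has upper density greater than $\frac12-\delta$, the free boundary is a $C^{1,\alpha}$-surface.
\item The other free boundary points of positive lower density form a countably $(n-2)$-rectifiable set.
\item The whole free boundary is countably $(n-1)$-rectifiable, and $\{\bu=0\}$ has locally finite perimeter.
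\end{enumerate}

The dimension in (2) is optimal. In Theorems \ref{corner1} and \ref{corner2} we construct solutions whose coincidence set is a wedge of opening strictly between $0$ and $\pi$. They exist for \eqref{diff} whenever two of the $d_i$ differ, and for \eqref{force} whenever $\bff$ is a small non-zero constant. As a consequence, Caffarelli's alternative holds for \eqref{diff} exactly when all $d_i$ are equal (Corollary \ref{iff}).

The regularity in (1) is optimal too, in the sense that no exponent works for all $H$. By Theorem \ref{rough}, if $d_1/d_2>8/3$ the regular part of the free boundary in \eqref{diff} need not be $C^{1,1}$. Its H\"older exponent can be arbitrarily small when $d_1/d_2$ is large.

The proof of (1) rests on the quantity
$$\Phi=\sum_{i<j}\Big(\|\partial_i\bu\|^2\|\partial_j\bu\|^2-\langle\partial_i\bu,\partial_j\bu\rangle^2\Big),$$
computed for rescalings of $\bu$ with a Gaussian weight. It vanishes exactly on functions of one variable. We show that it decays like a power of the radius wherever the coincidence set is thick (Lemma \ref{gram} and Proposition \ref{decay}). As in \cite{ACF} and its Gaussian version \cite{C93}, the logarithmic derivative of a product is a sum of two Rayleigh quotients. Here orthogonality takes the place of disjoint supports. We never need to know which half-space solution $\bu$ is close to, or whether blow-ups are unique.

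Section \ref{sec:spec} contains the inequality for the two Rayleigh quotients. Sections \ref{sec:tools} to \ref{sec:decay} lead from it to regularity at flat points. Section \ref{sec:hom} treats homogeneous solutions, including the wedges. The main theorem is proved in Section \ref{sec:reg}, where rectifiability is obtained by the method of Naber and Valtorta \cite{NV}. Section \ref{sec:rough} contains the non-smooth example.

\subsection{Notation}
We write $\Omega(\bu)=\{\bu\ne0\}$, $\Lambda(\bu)=\{\bu=0\}$, $\Gamma(\bu)=D\cap\partial\Omega(\bu)$ and $\Gamma_0(\bu)=\Gamma(\bu)\cap\{\nabla\bu=0\}$, and often omit $\bu$. The upper and lower Lebesgue densities of $\Lambda$ at $x$ are $\Theta^*(x)$ and $\Theta_*(x)$. Rescalings are denoted by
$$\bu_{x,r}(y)=r^{-2}\bu(x+ry),\qquad \bu_r=\bu_{0,r}.$$
A \emph{half-space solution} is a solution of the form $\frac12(x\cdot e)_+^2\,\ba$ with $|e|=1$ and $\ba\neq0$. A constant is \emph{universal} if it depends only on $n,m,H,\lambda$. For maps $\bv,\bw$ we put
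$$P_\bw(\bv)=\frac1{|\bw|}\Big(|\bv|^2-\frac{(\bv\cdot\bw)^2}{|\bw|^2}\Big)\ \text{ where }\bw\ne0,\qquad P_\bw(\bv)=0\ \text{ elsewhere}.$$

The standard Gaussian measure on $\R^n$ is $\gamma$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ refer to $L^2(\gamma)$. Recall that $W^{1,2}(\gamma)$ embeds compactly in $L^2(\gamma)$. The operator $N=-\Delta+y\cdot\nabla$ has the eigenvalues $j=0,1,2,\dots$, with the Hermite polynomials of degree $j$ as eigenfunctions. In particular $\|\nabla v\|\ge\|v\|$ if $v$ has mean zero, with equality only for linear $v$.

\section{A spectral inequality}\label{sec:spec}

The following inequality does not involve the equation, so we prove it first.

\begin{thm}\label{spec}
Let $\theta>0$ and $M\ge1$. There are $\epsilon,\alpha\in(0,\frac14)$, depending only on $n,m,\theta,M$, with the following property. Let $B$ be a ball of radius $1/\epsilon$ with $\dist(0,\partial B)\le\epsilon$. Let $\bw:B_1\to\R^m$ satisfy
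$$\Lip\bw\le M,\qquad \sup_{B_1}|\bw|\ge1/M,\qquad \bw=0\text{ in }B\cap B_1.$$
If $\bv^1,\bv^2\in W^{1,2}(\gamma;\R^m)$ are orthonormal in $L^2(\gamma)$ and vanish in $B$, then
$$\sum_{i=1}^2\Big(\|\nabla\bv^i\|^2+\theta\int_{B_1}P_\bw(\bv^i)\,d\gamma\Big)\ge2+\alpha.$$
\end{thm}

\begin{proof}
Suppose that the statement fails for $\epsilon=\alpha=1/j$, with data $B^j,\bw_j,\bv^i_j$. Along a subsequence the balls converge to a half-space $\{y\cdot e<0\}$, and $\bw_j\to\bw\not\equiv0$ uniformly. Also $\bv_j^i\to\bv^i$ weakly in $W^{1,2}(\gamma)$ and strongly in $L^2(\gamma)$. The limits vanish in the half-space, and $\bv^1,\bv^2$ are orthonormal.

The odd reflection of $\bv^i$ has mean zero. Hence $\|\nabla\bv^i\|\ge1$, with equality only if $\bv^i=(y\cdot e)_+\ba^i$. By lower semicontinuity equality holds for both $i$, and $\int_{B_1}P_{\bw_j}(\bv^i_j)\,d\gamma\to0$. Choose a small ball on which $|\bw|$ is bounded from below. It lies in $\{y\cdot e>0\}$, and $P_\bw(\bv^i)=0$ on it. So $\ba^1$ and $\ba^2$ are both parallel to $\bw$ there. But they are non-zero and orthogonal.
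\end{proof}

\section{Technical tools}\label{sec:tools}

Let $K=\partial H(0)$. This is a compact convex set, and
$$\partial H(\bp)=\{\xi\in K:\ \xi\cdot\bp=H(\bp)\}.$$
By \eqref{H1}, $\bff$ takes values in $K$. Every solution therefore satisfies
\begin{equation}\label{basic}
|\Delta\bu|\le\diam K,\qquad \bu\cdot\Delta\bu\ge\lambda|\bu|.
\end{equation}
Thus solutions obey local $W^{2,p}$ estimates for all $p<\infty$. The description of $\partial H$ also shows that locally uniform limits of solutions are solutions, provided that the forces converge locally uniformly.

\begin{lem}[Non-degeneracy]\label{ndeg}
The function $|\bu|$ is subharmonic. If $x\in\overline\Omega$ and $B_r(x)\Subset D$, then $\sup_{B_r(x)}|\bu|\ge\lambda r^2/2n$. If $x$ lies in the closure of a component of $\Omega$, the supremum may be restricted to that component.
\end{lem}

\begin{proof}
By \eqref{basic}, $\Delta|\bu|\ge\lambda$ in $\Omega$, which gives the first claim. For $x\in\Omega$ apply the maximum principle to $|\bu(z)|-\lambda|z-x|^2/2n$ in the component of $\Omega\cap B_r(x)$ containing $x$. The other points follow by approximation.
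\end{proof}

\begin{lem}\label{der}
Let $L=\Lip\bff$, $|e|=1$ and $\bv=\partial_e\bu$. In the sense of distributions,
\begin{equation}\label{bochner}
\tfrac12\Delta|\bv|^2\ge|\nabla\bv|^2+\theta P_\bu(\bv)-L|\bv|,\qquad \Delta|\nabla\bu|\ge-\sqrt n\,L.
\end{equation}
\end{lem}

\begin{proof}
Let $\xi\in\partial H(\bp)$ and $\xi'\in\partial H(\bp')$. Then $(\xi-\xi')\cdot(\bp-\bp')\ge0$. If $\bp,\bp'\ne0$, then \eqref{H2} improves this to
$$(\xi-\xi')\cdot(\bp-\bp')\ge\theta\Big(\frac{\bp}{|\bp|}-\frac{\bp'}{|\bp'|}\Big)\cdot(\bp-\bp').$$
So the difference quotients $\bv_h=(\bu(\cdot+he)-\bu)/h$ satisfy $\bv_h\cdot\Delta\bv_h\ge\theta p_h-L|\bv_h|$, where $p_h\ge0$ and $p_h\to P_\bu(\bv)$ pointwise in $\Omega$. Since $\bv_h\to\bv$ in $W^{1,2}_{\rm loc}$, Fatou's lemma gives the first inequality.

If $V_h$ collects the quotients in the $n$ coordinate directions, then for $\tau>0$
$$\Delta\sqrt{|V_h|^2+\tau}\ge\frac{V_h\cdot\Delta V_h}{\sqrt{|V_h|^2+\tau}}\ge-\sqrt n\,L.$$
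Let $h,\tau\to0$.
\end{proof}

\section{A quadratic growth estimate}

We need a growth constant that does not depend on the solution. The proof follows the quadratic part of $\bu$ from scale to scale, an idea used in \cite{ALS} and, for \eqref{asuw}, in \cite{DTW}.

\begin{prop}\label{growth}
There is a universal $C_0$ with the following property. Let $\bu$ be a solution in $B_R(x)$ with $|\bu|\le M$ and $x\in\Gamma_0$. Then
$$|\bu(z)|\le C_0|z-x|^2,\qquad|\nabla\bu(z)|\le C_0|z-x|\qquad\text{in }B_{r_0}(x),$$
where $r_0>0$ depends only on $M$, $R$ and universal quantities.
\end{prop}

\begin{proof}
Let $\zeta\in C_0^\infty(B_R(x))$ be a standard cut-off function equal to $1$ in $B_{R/2}(x)$. Put $\bw(y,s)=e^{2s}(\zeta\bu)(x+e^{-s}y)$ and $\bg=\Delta_y\bw$. Then
$$\partial_s\bw=(2-N)\bw-\bg.$$
Below, $c$ and $C$ are universal, while the meaning of ``large $s$'' may depend on $M$ and $R$. By \eqref{basic} and the decay of the Gaussian, for large $s$,
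$$\|\bg\|\le C,\qquad\langle\bg,\bw\rangle\ge\lambda\int|\bw|\,d\gamma-1.$$

Split $\bw=\bw_0+\bw_1+\bq+\bw_*$ into its Hermite components of degree $0$, $1$, $2$ and at least $3$. For $j=0,1$ we have $\bw_j'=(2-j)\bw_j-\bg_j$. Moreover $\|\bw\|=o(e^s)$, because $\bu$ and $\nabla\bu$ vanish at $x$. Integrating from $s=\infty$ gives $\|\bw_j\|\le C$. Next, $\|\bw_*\|'\le-\|\bw_*\|+C$, so $\|\bw_*\|\le C$ for large $s$. Consequently
$$\tfrac12(\|\bq\|^2)'=-\langle\bg,\bw\rangle+\langle\bg,\bw-\bq\rangle\le-\lambda\int|\bq|\,d\gamma+C\le-c\|\bq\|+C.$$
Thus $\|\bq\|$ decreases at a definite speed as long as it exceeds a universal constant. It follows that $\|\bw\|\le C$ for large $s$. Interior estimates for the Poisson equation finish the proof.
\end{proof}

\begin{cor}\label{measure}
The set $\Gamma_0$ has locally finite $\cH^{n-1}$-measure. Near a point of $\Gamma\setminus\Gamma_0$, the set $\Lambda$ is contained in a $C^1$-hypersurface. In particular $|\Gamma|=0$.
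\end{cor}

\begin{proof}
By Lemma \ref{der}, $\mu=\Delta|\nabla\bu|+\sqrt nL$ is a Radon measure. Let $x$ lie in a compact subset of $\Gamma_0$. The non-negative function $|\nabla\bu(z)|+L|z-x|^2/(2\sqrt n)$ has Laplacian $\mu$. Let $a(r)$ be its mean over $\partial B_r(x)$.

For small $r$ we have $a(r)\le Cr$ by Proposition \ref{growth}. We also have $a(r)\ge cr$, by Lemma \ref{ndeg} and subharmonicity. With $\tau=c/2C$ this gives
$$cr/2\le a(r)-a(\tau r)\le C_\tau r^{2-n}\mu(B_r(x)).$$
Vitali's covering lemma yields the first claim. The second follows from the implicit function theorem.
\end{proof}

\begin{definition}
The class $\cS$ consists of all solutions $\bu$ in $B_1$, with any force satisfying \eqref{H1} and $\Lip\bff\le1$, such that $0\in\Gamma_0(\bu)$, $|\bu(x)|\le C_0|x|^2$ and $|\nabla\bu(x)|\le C_0|x|$.
\end{definition}

If $\bu$ is any solution and $x\in\Gamma_0$, then $\bu_{x,r_0}\in\cS$ for some $r_0$ which is locally uniform in $x$.

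\begin{remark}\label{compact}
Let $\bu^j\in\cS$ and $r_j\to0$. A subsequence of $\bu^j_{r_j}$ converges in $C^1_{\rm loc}(\R^n)$ to a solution $\bw$ with constant force. By Lemma \ref{ndeg}, $0\in\Gamma_0(\bw)$, and $\bu^j_{r_j}$ vanishes on any compact subset of the interior of $\Lambda(\bw)$ for large $j$. Since $|\Gamma(\bw)|=0$, the coincidence sets converge in $L^1_{\rm loc}$.
\end{remark}

\section{Monotonicity formulas and consequences}

The first formula is that of Weiss \cite{W}, in the form given in \cite{ASUW}. Put
$$Z_x(z)=(z-x)\cdot\nabla\bu(z)-2\bu(z).$$

\begin{lem}\label{weiss}
For $x$ in a compact subset of $\Gamma_0$ and small $r$, let
\begin{align*}
W(x,r)={}&\int_{B_1}\big(|\nabla\bu_{x,r}|^2+2H(\bu_{x,r})-2\bff(x)\cdot\bu_{x,r}\big)\\
&-2\int_{\partial B_1}|\bu_{x,r}|^2\,d\cH^{n-1}+C_1r.
\end{align*}
Then $W$ is bounded, and for a suitable constant $C_1$,
$$\partial_rW(x,r)\ge2r^{-n-4}\int_{\partial B_r(x)}|Z_x|^2\,d\cH^{n-1}.$$
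\end{lem}

\begin{proof}
Let $\dot\bu=\partial_r\bu_{x,r}=r^{-3}Z_x(x+r\,\cdot)$. For a.e.\ $(y,r)$, the derivative of $H(\bu_{x,r}(y))$ in $r$ exists. It then equals $\xi\cdot\dot\bu$ for every $\xi\in\partial H(\bu_{x,r}(y))$, since $\xi\cdot\bp\le H(\bp)$ with equality at $\bp=\bu_{x,r}(y)$. Integrating by parts and using \eqref{system}, we obtain
$$\partial_rW=2r\int_{\partial B_1}|\dot\bu|^2\,d\cH^{n-1}+2\int_{B_1}(\bff(x+ry)-\bff(x))\cdot\dot\bu\,dy+C_1.$$
By Proposition \ref{growth}, $W$ is bounded and $|\dot\bu|\le C/r$. So the second integral is bounded.
\end{proof}

A \emph{cone} is a non-zero solution in $\R^n$, homogeneous of degree $2$, with a constant force satisfying \eqref{H1}. Cones belong to $\cS$ by Proposition \ref{growth}. The \emph{density} of a cone $\bw$ is $|\Lambda(\bw)\cap B_1|/|B_1|$.

Since $W(x,0+)$ is finite, Lemma \ref{weiss} shows that every blow-up $\lim\bu_{x,r_j}$ at $x\in\Gamma_0$ is a cone. By Remark \ref{compact}, $\Theta^*(x)$ and $\Theta_*(x)$ are the largest and the smallest density of a blow-up at $x$.

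We turn to the second formula. Fix $\eta\in C_0^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ in $B_{1/2}$. For $\bu\in\cS$, $r\le\frac12$ and $e\in\R^n$ put
$$\bv^r_e(y)=\eta(ry)\,\partial_e\bu_r(y).$$
Define the symmetric matrix $S(r)$ by $S(r)e\cdot e'=\langle\bv_e^r,\bv_{e'}^r\rangle$. Let $\sigma_1\ge\dots\ge\sigma_n\ge0$ be its eigenvalues, and let
$$\Phi(r)=\sum_{i<j}\sigma_i\sigma_j=\sum_{i<j}(S_{ii}S_{jj}-S_{ij}^2).$$
The growth bound, Lemma \ref{ndeg} and interior $C^{1,1/2}$ estimates give
\begin{equation}\label{top}
c\le\sigma_1(r)\le C
\end{equation}
with universal constants. From now on $\epsilon$ and $\alpha$ are the constants of Theorem \ref{spec} for $M=\max(1,C_0,2n/\lambda)$.

\begin{definition}
A solution $\bu\in\cS$ is \emph{flat at scale} $r\le\epsilon/4$ if $\bu_r$ vanishes in a ball $B$ of radius $1/\epsilon$ with $\dist(0,\partial B)\le\epsilon$.
\end{definition}

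\begin{lem}\label{gram}
If $\bu\in\cS$ is flat at scale $r$, then $r\Phi'(r)\ge2\alpha\Phi(r)-Cr$ with $C$ universal. Hence, if $\bu$ is flat at all scales in $[r,r_1]$,
\begin{equation}\label{gramint}
\Phi(r)\le(r/r_1)^{2\alpha}\big(\Phi(r_1)+Cr_1\big).
\end{equation}
\end{lem}

\begin{proof}
The kernel $G_r(x)=(2\pi r^2)^{-n/2}e^{-|x|^2/2r^2}$ satisfies $r\partial_rG_r=r^2\Delta G_r$. For a unit vector $e$ we have $S(r)e\cdot e=r^{-2}\int|\eta\,\partial_e\bu|^2G_r\,dx$. Differentiating and using \eqref{bochner}, we find
$$rS'(r)e\cdot e\ge2J(\bv^r_e)-2S(r)e\cdot e-Cr,\qquad J(\bv):=\|\nabla\bv\|^2+\theta\int_{B_1}P_{\bu_r}(\bv)\,d\gamma.$$
The error $Cr$ accounts for $\int\eta^2|\partial_e\bu|G_r$ and for the terms containing derivatives of $\eta$, which are exponentially small.

Choose coordinates in which $S$ is diagonal at the given $r$, and write $\bv_i$ for $\bv^r_e$ with $e$ the $i$-th unit vector. The $\bv_i$ are orthogonal and $\|\bv_i\|^2=\sigma_i$. Therefore
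$$r\Phi'=\sum_{i<j}(\sigma_j\,rS_{ii}'+\sigma_i\,rS'_{jj})\ge2\sum_{i<j}\big(\sigma_jJ(\bv_i)+\sigma_iJ(\bv_j)-2\sigma_i\sigma_j\big)-Cr.$$
Each bracket is at least $\alpha\sigma_i\sigma_j$. This is clear if $\sigma_i\sigma_j=0$. Otherwise apply Theorem \ref{spec} to $\bu_r$ and the pair $\bv_i/\sqrt{\sigma_i}$, $\bv_j/\sqrt{\sigma_j}$. Finally, \eqref{gramint} follows by integrating $(r^{-2\alpha}\Phi)'\ge-Cr^{-2\alpha}$.
\end{proof}

\section{A decay estimate and regularity at flat points}\label{sec:decay}

Flatness makes $\Phi$ decay. In turn, smallness of $\Phi$ carries flatness to the next scale.

\begin{prop}\label{decay}
There is a universal $\delta_1\in(0,\epsilon/4)$ with the following property. Let $\bu\in\cS$ be flat at all scales in $[r_1/2,r_1]$, and let $r_1+\Phi(r_1)\le\delta_1$. Then $\bu$ is flat at all scales $r\le r_1$, and there is a unit vector $\nu$ such that
\begin{equation}\label{tilt}
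\int_{B_1}|\nabla\bu_r-\partial_\nu\bu_r\otimes\nu|^2\le C(r/r_1)^{2\alpha}\qquad\text{for }r\le r_1.
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1:} \emph{There is a universal $\delta_2>0$ such that flatness at a scale $r\le\delta_2$ with $\Phi(r)\le\delta_2$ implies flatness at all scales in $[r/4,r/2]$.}

Otherwise take counterexamples $\bu^j,r_j$ with $\delta_2=1/j$, and a limit $\bw$ as in Remark \ref{compact}. The Gram matrix of the $\partial_i\bw$ has rank one, so $\bw=\bg(y\cdot e)$ for a unit vector $e$. By Lemma \ref{ndeg}, $|\bg|$ is convex, so its zero set is an interval. This interval has $0$ as an endpoint, because $0\in\Gamma(\bw)$. Its length is at least $2/\epsilon$, because $\bw$ vanishes in a ball of radius $1/\epsilon$. After replacing $e$ by $-e$ if necessary,
\begin{equation}\label{profile}
\bg=0\ \text{ on }[-2/\epsilon,0],\qquad \bg\ne0\ \text{ on }(0,\infty).
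\end{equation}
Let $B$ be the ball of radius $1/\epsilon$ centred at $-(1/\epsilon+\epsilon/2)e$. The balls $tB$ with $t\in[\frac14,\frac12]$ lie in a compact subset of $\{-2/\epsilon<y\cdot e<0\}$. So $\bu^j_{r_j}$ vanishes in all of them for large $j$, a contradiction.

\textbf{Step 2:} \emph{Iteration.} Suppose that $\bu$ is flat on $[\rho,r_1]$, where $\rho\le r_1/2$. If $\delta_1$ is small, \eqref{gramint} gives $\Phi\le\delta_2$ on this interval. By Step 1, $\bu$ is flat on $[\rho/4,r_1]$. Hence $\bu$ is flat at all scales, and by \eqref{top} and \eqref{gramint},
$$\sigma_2(r)\le C(r/r_1)^{2\alpha}.$$

\textbf{Step 3:} \emph{The direction.} Let $e(r)$ be a unit eigenvector for $\sigma_1(r)$. For $\rho\in[r/2,r]$, comparison of the kernels gives $S(\rho)\le2^{n+2}S(r)$. If $\tau\perp e(r)$ is a unit vector, then
$$\sigma_1(\rho)\,(e(\rho)\cdot\tau)^2\le S(\rho)\tau\cdot\tau\le2^{n+2}\sigma_2(r).$$
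Summing over dyadic scales, we see that the lines $\R e(r)$ converge to a line $\R\nu$ at the rate $(r/r_1)^\alpha$. Together with the bound on $\sigma_2$ this proves \eqref{tilt}.
\end{proof}

\begin{definition}
A point $x\in\Gamma$ is \emph{regular} if, near $x$ and in suitable coordinates, $\Lambda=\{x_n\le\varphi(x')\}$ with $\varphi\in C^{1,\alpha}$.
\end{definition}

\begin{thm}\label{flat}
Let $\bu^j$ be solutions in $B_1$ whose forces are uniformly Lipschitz and satisfy \eqref{H1}. Suppose that $\bu^j$ converges uniformly to a half-space solution $\bh$. Then for large $j$ every point of $\Gamma_0(\bu^j)\cap B_{1/2}$ is regular.
\end{thm}

\begin{proof}
Choose $r_0<\frac14$, independent of $j$, such that $\bu^j_{x,r_0}\in\cS$ for all $x\in\Gamma_0(\bu^j)\cap B_{1/2}$. By Lemma \ref{ndeg} these points approach the hyperplane $\Gamma(\bh)$. So $\bu^j_{x,r_0}\to\bh$ in $C^1(\overline{B_1})$, uniformly in $x$. Since $\Phi\equiv0$ for $\bh$, Lemma \ref{ndeg} shows that for large $j$ all these rescalings satisfy the hypotheses of Proposition \ref{decay} with $r_1=\delta_1/2$.

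Fix such a $j$, and write $\bu=\bu^j$ and $F=\Gamma_0(\bu)\cap B_{1/2}$. For each $x\in F$ we obtain a unit vector $\nu(x)$ such that, for small $r$,
\begin{equation}\label{tilt2}
\int_{B_r(x)}|\nabla\bu-\partial_{\nu(x)}\bu\otimes\nu(x)|^2\le Cr^{n+2+2\alpha},\qquad\int_{B_r(x)}|\nabla\bu|^2\ge cr^{n+2}.
\end{equation}
Let $x,z\in F$ and $r=|x-z|$. Using \eqref{tilt2} in $B_r(x)$ and in $B_{2r}(z)\supset B_r(x)$, we get $|\nu(x)\cdot\tau|\le Cr^\alpha$ for every unit vector $\tau\perp\nu(z)$. Thus $\nu$ is $\alpha$-H\"older continuous up to sign.

If $x_k\in F$ and $r_k\to0$, then by \eqref{tilt2} every limit of $\bu_{x_k,r_k}$ depends only on the direction $\lim\nu(x_k)$. By flatness its profile satisfies \eqref{profile}. Hence for each $\tau\in(0,\frac1{10}]$ there is $r_\tau>0$ such that for all $x\in F$ and $r\le r_\tau$, with the right choice of sign for $\nu(x)$,
\begin{equation}\label{cones}
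\begin{aligned}
\bu&=0&&\text{in }\{z\in B_r(x):(z-x)\cdot\nu(x)<-\tau r\},\\
\bu&\ne0&&\text{in }\{z\in B_r(x):(z-x)\cdot\nu(x)>\tau r\}.
\end{aligned}
\end{equation}
The sign cannot jump as $r$ varies. Comparing \eqref{cones} at nearby points for one fixed $r$, we see that it is consistent in $x$ as well. So $\nu\in C^{0,\alpha}(F)$.

Let $x^0\in F$, and take $\nu(x^0)$ as the vertical direction. Consider a small cylinder centred at $x^0$ with equal radius and half-height. Its bottom lies in the interior $\Lambda^\circ$ and its top lies in $\Omega$. On each vertical segment, the lowest point outside $\Lambda^\circ$ belongs to $F$. By \eqref{cones} at that point, the rest of the segment lies in $\Omega$. Therefore $\Lambda$ is, within the cylinder, the subgraph of a function whose graph lies in $F$. By \eqref{cones} again, this function is differentiable and its graph has the normal $\nu$.
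\end{proof}

\section{Homogeneous solutions}\label{sec:hom}

\begin{prop}\label{gap}
There is a universal $\delta\in(0,\frac12)$ such that every cone of density greater than $\frac12-\delta$ is a half-space solution.
\end{prop}

\begin{proof}
Let $\bw^j$ be cones of density greater than $\frac12-\frac1j$. A subsequence converges to a cone $\bw$ of density at least $\frac12$. The function $V=|\nabla\bw|$ is homogeneous of degree one, and it is subharmonic by Lemma \ref{der}. On the unit sphere it therefore satisfies $\int|\nabla_{\partial B_1}V|^2\le(n-1)\int V^2$, and it vanishes on at least half of the sphere. The Faber--Krahn inequality on the sphere and its case of equality (Theorem \ref{fk} in the Appendix) show that $V$ vanishes in a half-space. So does $\bw$.

By Remark \ref{compact} and homogeneity, $\bw^j$ is flat at all small scales when $j$ is large. Then \eqref{gramint} gives $\Phi(0+)=0$ for $\bw^j$. But $S(0+)$ is the Gram matrix of the $\partial_i\bw^j$. So $\bw^j$ depends on one variable. As it vanishes in a ball, it is a half-space solution.
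\end{proof}

\begin{lem}\label{mvar}
A cone $\bw$ of positive density is invariant under translations in the kernel of the $m\times n$ matrix $\int\nabla\bw\,d\gamma$. In particular it depends on at most $m$ variables.
\end{lem}

\begin{proof}
Let $e$ belong to the kernel and $\bv=\partial_e\bw$. By \eqref{bochner} and homogeneity,
$$2\|\nabla\bv\|^2\le\int y\cdot\nabla|\bv|^2\,d\gamma=2\|\bv\|^2.$$
Since $\bv$ has mean zero, it is linear. It vanishes on a set of positive measure, so $\bv=0$.
\end{proof}

Next we decide whether densities strictly between $0$ and $\frac12$ occur. In the isotropic case they do not.

\begin{lem}\label{equal}
Every cone for \eqref{asuw} has density $0$ or $\frac12$.
\end{lem}

\begin{proof}
Let $\bw$ have positive density. By Lemma \ref{mvar} we may regard it as a cone in $\R^k$, where $k$ is the rank of $\int\nabla\bw\,d\gamma$. The span $X$ of its components then has dimension at least $k$. The case $k=1$ is clear, so let $k\ge2$. Put $U=|\bw|$. If $U\in X$, then $\Delta U=\chi_{\{U>0\}}$, and the claim follows from the scalar classification \cite{C98}. So assume that $Y=X+\R U$ has dimension at least $k+1$.

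All integrals below are averages over the unit sphere of $\R^k$. There $A\bw=\chi_\Omega\bw/U$, where $A=\Delta_{\partial B_1}+2k$. The operator $A$ equals $2k$ on constants and $k+1$ on linear functions, and its other eigenvalues are non-positive. Thus $(k+1)A\le A^2$, and
\begin{equation}\label{upper}
(k+1)\int U=(k+1)\int\bw\cdot A\bw\le\int|A\bw|^2<1.
\end{equation}

Consider on $Y$ the quadratic forms
$$a(\zeta)=\int\big(2k\zeta^2-|\nabla_{\partial B_1}\zeta|^2\big),\qquad Q(\zeta)=\int\chi_\Omega\frac{\zeta^2}U-a(\zeta).$$
By the equation, $X$ is $Q$-orthogonal to all of $Y$. Also $Q(U)\le\sum Q(w_i)=0$. So $Q\le0$ on $Y$, and $a$ is positive definite on $Y$. The orthogonal projection from $Y$ to the affine functions is therefore injective, and hence onto.

Choose $\zeta_i\in Y$ with projection $x_i$, and let $\zeta=(\zeta_1,\dots,\zeta_k)$. Then $\sum a(\zeta_i)\le k+1$, and
$$1=\Big(\int\zeta\cdot x\Big)^2\le\int U\int\chi_\Omega\frac{|\zeta|^2}U\le(k+1)\int U.$$
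This contradicts \eqref{upper}.
\end{proof}

The next two theorems show that this property is unstable. In both we look for $\bu=r^2\bg(t)$ in polar coordinates $(r,t)$, with
\begin{equation}\label{init}
\bg(0)=(0,p),\qquad\bg'(0)=(q,0),\qquad p,q>0.
\end{equation}
Suppose that $\bg$ first vanishes at a time $T\in(\pi/2,\pi)$, and that $\bg'(T)=0$. Extend $g_1$ oddly and $g_2$ evenly, and put $\bg=0$ for $T\le|t|\le\pi$. This gives a $C^{1,1}$ cone whose coincidence set is a sector of opening $2\pi-2T\in(0,\pi)$. We use the notation
$$\bg=\rho(\sin\psi,\cos\psi),\qquad \ell=g_2g_1'-g_1g_2'=\rho^2\psi'.$$
In both cases $g_1''+4g_1$ is a positive multiple of $g_1/\rho$. By variation of constants, as long as the solution exists,
\begin{equation}\label{sturm}
g_1(t)>\tfrac q2\sin2t\qquad\text{for }0<t\le\pi/2.
\end{equation}

\begin{thm}\label{corner1}
Let $n=m=2$ and $d_1\ne d_2$. Then \eqref{diff} has a cone whose coincidence set is a sector of opening in $(0,\pi)$.
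\end{thm}

\begin{proof}
Put $\kappa_i=1/d_i$. We may assume $\kappa_1<\kappa_2$. The equations are $g_i''+4g_i=\kappa_ig_i/\rho$. We work on the zero level of the conserved energy,
\begin{equation}\label{energy1}
\sum_{i=1}^2\frac{(g_i')^2+4g_i^2}{2\kappa_i}=\rho.
\end{equation}
Thus $0<p<\kappa_2/2$ and $q^2=2\kappa_1p(1-2p/\kappa_2)$. By \eqref{energy1}, $\bg$ is bounded and $|\bg'|\le C\sqrt\rho$. Moreover
$$\ell(0)=pq,\qquad\ell'=-(\kappa_2-\kappa_1)g_1g_2/\rho.$$
Let $[0,T)$ be the maximal interval on which $g_2>0$ and $\ell>0$. On it $\psi$ increases strictly within $[0,\pi/2)$. If $t\ge0$ and $t+\pi\le T$, it follows that
\begin{equation}\label{period}
g_1(t+\pi)-g_1(t)=-\frac{\kappa_1}2\int_0^\pi\sin2s\,\sin\psi(t+s)\,ds>0.
\end{equation}

\textbf{Step 1:} \emph{$T$ is finite.} Otherwise \eqref{period} gives $g_1\ge c>0$ on $[\pi,\infty)$. The equation for $\ell$ then gives $\int_0^\infty g_2<\infty$. Since $g_2''$ is bounded, $g_2$ and $g_2'$ tend to zero. A sequence of translates of $g_1$ therefore converges to a solution of $g''+4g=\kappa_1$ with zero energy. Such a solution is $\frac{\kappa_1}2\sin^2(t-t_0)$, which contradicts $g_1\ge c$.

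So exactly one of the following holds:
$$\text{(A) } g_2(T)>0,\ \ell(T)=0;\qquad\text{(B) } g_2(T)=0,\ g_1(T)>0;\qquad\text{(C) }\bg(T)=0.$$
In case (A), $\ell'(T)<0$. In case (B), $g_2'(T)<0$ by uniqueness for the linear equation satisfied by $g_2$, and so $\ell(T)>0$. Hence (A) and (B) each hold for an open set of $p$.

\textbf{Step 2:} \emph{{\rm(B)} fails for small $p$.} We have
\begin{equation}\label{g2}
g_2(t)=p\cos2t+\frac{\kappa_2}2\int_0^t\sin2(t-s)\cos\psi(s)\,ds.
\end{equation}
In case (B) this shows that $T\ge\pi/4$ and that $g_2\ge p\cos2t$ on $[0,\pi/4]$. At time $\sqrt p$ we have $\rho\le Cp$ by \eqref{energy1}, and $g_1\ge cp$ by \eqref{sturm}. So $\sin\psi\ge c$ on $[\sqrt p,\pi/4]$, and
$$pq\ge(\kappa_2-\kappa_1)\int_0^{\pi/4}g_2\sin\psi\ge cp.$$
This is impossible for small $p$, since $q\to0$.

\textbf{Step 3:} \emph{{\rm(A)} fails for $p$ close to $\kappa_2/2$.} In case (A), $\ell$ is negative and decreasing after time $T$, for as long as $\bg$ stays in the open first quadrant. The orbit can thus leave the quadrant neither through $\{g_2=0\}$ nor through the origin. By \eqref{sturm} it stays in the quadrant on $(0,\pi/2]$. Now \eqref{g2} at $t=\pi/2$ gives
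$$\frac{\kappa_2}2\int_0^{\pi/2}\sin2s\,(1-\cos\psi)\,ds<\frac{\kappa_2}2-p\le Cq^2.$$
By \eqref{sturm}, $1-\cos\psi\ge\frac12\sin^2\psi\ge q^2\sin^2(2s)/8\rho^2$. Therefore $\int_0^{\pi/2}\rho^{-2}\sin^32s\,ds\le C$. As $p\to\kappa_2/2$, we have $\rho\to\frac{\kappa_2}2\cos^2s$ on $[0,\pi/2)$. Since $\sin^32s/\cos^4s$ is not integrable, Fatou's lemma excludes a sequence of such $p$.

\textbf{Step 4:} \emph{Conclusion.} The interval $(0,\kappa_2/2)$ is connected, so (C) holds for some $p$. Then $\bg'(T)=0$ by \eqref{energy1}. We have $T>\pi/2$ by \eqref{sturm}. If $T\ge\pi$, then \eqref{period} would give $0=g_1(T)>g_1(T-\pi)\ge0$. So $T<\pi$.
\end{proof}

\begin{thm}\label{corner2}
Let $n=m=2$. For every sufficiently small constant vector $\bff\ne0$, the system \eqref{force} has a cone whose coincidence set is a sector of opening in $(0,\pi)$.
\end{thm}

\begin{proof}
After a rotation, $\bff=-\phi\,\be^2$ with $\phi>0$. The equation is $\bg''+4\bg=\bg/\rho+\phi\,\be^2$. In \eqref{init} we take
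$$\phi/4\le p\le\sqrt\phi,\qquad q^2=2p(1+\phi-2p),$$
so that the energy is again zero. With $\mu=\ell^2/\rho^3$ and $\sigma=\sqrt\rho$, a computation gives $\ell'=-\phi g_1$ and
\begin{align}
(\rho')^2/\rho+\mu+4\rho&=2(1+\phi\cos\psi),\label{energy2}\\
\rho''+4\rho&=1+\phi\cos\psi+\mu,\label{rhoeq}\\
\sigma''+\sigma&=3\mu/(4\sigma).\label{sigmaeq}
\end{align}
Let $T$ be the smaller of $\pi$ and the first zero of $\rho$. All estimates below hold on $[0,T)$ for small $\phi$, uniformly in $p$.

By \eqref{energy2}, $|\sigma'|\le1$. On $[0,\sqrt p/2]$ we therefore have $p/4\le\rho\le9p/4$, $\ell\ge cp^{3/2}$ and $\mu\ge c$. Variation of constants in \eqref{sigmaeq} now yields $\sigma(t)\ge c\sin t-C\sqrt p$. Also $|\ell|\le C(p^{3/2}+\phi)\le Cp$. It follows that $T\to\pi$ as $\phi\to0$, and that $\mu\le Cp^2$ on compact subsets of $(0,\pi)$. By \eqref{energy2} and \eqref{sigmaeq}, $\rho\to\frac12\sin^2t$ in $C^1_{\rm loc}(0,\pi)$. In particular, $\rho<\frac14$ and $\rho'<0$ at $t_0=5\pi/6$.

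It suffices to show that $T<\pi$ for some $p$, because then $\bg'(T)=0$ by conservation of energy. Suppose that $T=\pi$ for all $p$. Since $\rho'$ is bounded, $\mu$ is integrable, and \eqref{rhoeq} gives
$$\rho'(\pi-)=\int_0^\pi\cos2s\,(\phi\cos\psi+\mu)\,ds\ge c\sqrt p-C\phi-Cp^2>0.$$
So $\rho'$ has a first zero $\tau(p)$ in $(t_0,\pi)$. There $0<\rho<\frac14$. Hence $\mu>\frac12$ by \eqref{energy2}, and $\rho''>0$ by \eqref{rhoeq}. Thus $\tau(p)$ is continuous in $p$, and $\ell$ vanishes at neither end of $[0,\tau(p)]$.

All zeros of $\ell$ in this interval are simple. Indeed $\ell=\ell'=0$ would give $g_1=g_1'=0$, and then $g_1\equiv0$. So the number of zeros does not depend on $p$. For $p=\sqrt\phi$ there are none, since $\ell\ge c\phi^{3/4}-C\phi$. For $p=\phi/4$ there is at least one, since by \eqref{sturm}
$$\ell(\pi/2)\le pq-\phi q/2<0.$$
This is a contradiction.
\end{proof}

\section{Regularity}\label{sec:reg}

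For $0\le k\le n-1$, let $\Sigma^k$ be the set of points of $\Gamma_0$ at which no blow-up is invariant along a subspace of dimension $k+1$. Note that $\Sigma^{n-1}=\Gamma_0$. We follow \cite{NV}. The device of subtracting the radial derivatives based at two points appears in \cite{DMSV}. For a measure $\mu$ put
$$\cD_\mu(x,r)=\inf_\Pi\ r^{-k-2}\int_{B_r(x)}\dist(y,\Pi)^2\,d\mu(y),$$
where $\Pi$ ranges over the affine $k$-planes.

\begin{prop}\label{strata}
The set $\Sigma^k$ is countably $k$-rectifiable, and $\Sigma^0$ is countable.
\end{prop}

\begin{proof}
Fix a compact set $F\subset\Gamma_0$. Let $A(x,r)$ be the matrix with entries $r^{-n-2}\int_{B_r(x)}\partial_i\bu\cdot\partial_j\bu$. For $\tau>0$ let $\eta=c(n)\tau$, with a small constant $c(n)$ to be chosen. For small $\rho>0$, let $E$ be the set of $x\in F$ such that
$$W(x,\rho)-W(x,0+)\le\eta$$
and such that the $(k+1)$-th smallest eigenvalue of $A(x,r)$ is at least $\tau$ for all $r\le\rho$. The set $E$ is compact, because $W(\cdot,0+)$ is upper semicontinuous. By the compactness of rescalings, countably many such sets cover $\Sigma^k\cap F$. So it is enough to treat $E$.

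Put $\omega(x,r)=r^{-n-4}\int_{B_{2r}(x)}|Z_x|^2$. By Lemma \ref{weiss} and Fubini's theorem, for $x\in E$,
\begin{equation}\label{pinch}
\sup_{r\le\rho/2}\omega(x,r)+\int_0^{\rho/2}\omega(x,r)\frac{dr}r\le C(n)\eta.
\end{equation}
Let $x,y\in E$ with $|x-y|<r\le\rho/2$. Let $\Pi$ be the plane through $x$ spanned by the eigenvectors for the $k$ smallest eigenvalues of $A(x,r)$. Since $(y-x)\cdot\nabla\bu=Z_x-Z_y$,
\begin{equation}\label{plane}
\tau\dist(y,\Pi)^2\le A(x,r)(y-x)\cdot(y-x)\le2r^2\big(\omega(x,r)+\omega(y,r)\big).
\end{equation}
If $k=0$, take $r=2|x-y|$. For small $c(n)$, \eqref{pinch} and \eqref{plane} show that distinct points of $E$ are more than $\rho/4$ apart. So $E$ is finite.

Let $k\ge1$ and $R\le\rho/2$. Let $\mu$ be a measure on $E$ such that all balls of radius $r\le2R$ have measure at most $Mr^k$. Integrate \eqref{plane} in $y$, $x$ and $r$, and use \eqref{pinch}. This gives
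\begin{equation}\label{carleson}
\int_{B_R(z)}\int_0^R\cD_\mu(x,r)\frac{dr}r\,d\mu(x)\le C(n)c(n)M^2R^k.
\end{equation}

Apply this first to $\mu=\sum t^k\delta_{x_i}$, where the $x_i\in E$ are at least $2t$ apart. Here $\cD_\mu(x_i,r)=0$ for $r\le2t$, so the bound on balls is needed only for $r\ge t$. We claim that $\mu(B_r(z))\le D_nr^k$ for all $z$ and $t\le r\le\rho/8$, where $D_n$ is the constant of Theorem \ref{nv} in the Appendix. This is clear for $r=t$. Suppose that it holds for radii up to $s\le\rho/8$. By covering, it holds with the constant $C(n)D_n$ for radii up to $8s$. If $c(n)$ is small, \eqref{carleson} then verifies the hypothesis of Theorem \ref{nv} for the restriction of $\mu$ to any ball of radius between $s$ and $2s$, after rescaling. So the claim holds for radii up to $2s$, and it follows by induction.

Letting $t\to0$, we obtain $\cH^k(E\cap B_r(z))\le C(n)r^k$ for small $r$. Now \eqref{carleson} applies to the restriction of $\cH^k$ to $E$, and Theorem \ref{at} shows that $E$ is $k$-rectifiable.
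\end{proof}

\begin{thm}[Structure of the free boundary]\label{main}
Assume \eqref{H1} and \eqref{H2}. There are $\delta,\alpha>0$, depending only on $n,m,H,\lambda$, such that the following holds for every solution of \eqref{system}.
\begin{enumerate}
\item If $x\in\Gamma$ and $\Theta^*(x)>\frac12-\delta$, then $x$ is regular. That is, near $x$ the coincidence set is the subgraph of a $C^{1,\alpha}$ function.
\item The set $\Sigma$ of non-regular points $x\in\Gamma$ with $\Theta_*(x)>0$ is countably $(n-2)$-rectifiable. It is countable if $n=2$, and empty if $m=1$.
\item The set $\Gamma$ is countably $(n-1)$-rectifiable, $\Gamma_0$ has locally finite $\cH^{n-1}$-measure, and $\Lambda$ has locally finite perimeter.
\end{enumerate}
For all $n,m\ge2$ there are examples in which $\Sigma$ is a plane of dimension $n-2$.
\end{thm}

\begin{proof}
By Corollary \ref{measure}, $\Lambda$ has density zero at every point of $\Gamma\setminus\Gamma_0$.

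(1) We have $x\in\Gamma_0$, and some blow-up $\lim\bu_{x,r_j}$ has density greater than $\frac12-\delta$. By Proposition \ref{gap} it is a half-space solution. Apply Theorem \ref{flat} to the sequence $\bu_{x,r_j}$.

(2) If $x\in\Sigma$, then $x\in\Gamma_0$, and by (1) every blow-up at $x$ has density in $(0,\frac12-\delta]$. A cone depending on one variable has density $0$ or $\frac12$. Hence $\Sigma\subset\Sigma^{n-2}$, and Proposition \ref{strata} applies. If $m=1$, then $\Sigma$ is empty by Lemma \ref{mvar}.

(3) Combine Corollary \ref{measure} with Proposition \ref{strata} for $k=n-1$. The measure-theoretic boundary of $\Lambda$ lies in $\Gamma_0$, so Federer's criterion gives finite perimeter.

For the examples, add dummy variables and zero components to the cones of Theorems \ref{corner1} and \ref{corner2}.
\end{proof}

\begin{cor}[Caffarelli's alternative]\label{iff}
Let $n,m\ge2$. The following are equivalent.
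\begin{enumerate}
\item For every solution of \eqref{diff}, each free boundary point is either regular or a point where $\Lambda$ has density zero.
\item $d_1=\dots=d_m$.
\end{enumerate}
\end{cor}

\begin{proof}
If two coefficients differ, use Theorem \ref{corner1}. If all are equal, multiply $\bu$ by $d_1$ and use Lemma \ref{equal} and Theorem \ref{main}(1).
\end{proof}

\begin{remark}
Part (3) of Theorem \ref{main} and Proposition \ref{strata} do not use $\theta>0$. They hold for every convex one-homogeneous $H$ satisfying \eqref{H1}. Part (1) does need \eqref{H2}. For $H(\bp)=|p_1|+|p_2|$ the system decouples, and the cones $\frac12((x\cdot e)_+^2,(x\cdot e')_+^2)$ take every density in $[0,\frac12]$.
\end{remark}

\section{Regular points need not be smooth}\label{sec:rough}

For \eqref{diff} with $d_1>d_2$ there are half-space solutions in each of the two coordinate directions of the target. We perturb the one in direction $\be^2$. Along the free boundary this creates a layer of varying thickness in which $u_1$ is not negligible, and a smooth free boundary cannot accommodate this layer.

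\begin{thm}\label{rough}
Let $n=m=2$ and $d_1/d_2>8/3$. Define $\beta\in(1,\frac32)$ by $\beta(\beta-1)=2d_2/d_1$, and let
$$\alpha_*=\frac{\beta-1}{2-\beta}\in(0,1).$$
Then \eqref{diff} has a solution with a regular point near which the free boundary is not $C^{1,a}$ for any $a>\alpha_*$. Note that $\alpha_*\to0$ as $d_1/d_2\to\infty$.
\end{thm}

\begin{proof}
We normalise $d_2=1$ and put $\kappa=1/d_1$. In $\Omega$ we then have $\Delta u_1=\kappa u_1/|\bu|$ and $\Delta u_2=u_2/|\bu|$. Let $\bh=\frac12(x_2)_+^2\,\be^2$.

\textbf{Step 1:} \emph{The solution.} Let $\bu$ be the minimiser in $B_1$ with boundary values $\bh+\tau x_1(x_2)_+\be^1$, where $\tau>0$ is small. By uniqueness, $u_1$ is odd and $u_2$ is even in $x_1$. The map $(\operatorname{sign}(x_1)|u_1|,|u_2|)$ has the same energy and boundary values, so $x_1u_1\ge0$ and $u_2\ge0$. As $\tau\to0$, $\bu\to\bh$ uniformly. For small $\tau$ the conclusion of Theorem \ref{flat} holds, together with \eqref{tilt2}.

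Move up the $x_2$-axis from $(0,-\frac14)\in\Lambda^\circ$ to the first point $x^0$ outside $\Lambda^\circ$. It belongs to $\Gamma_0\cap B_{1/2}$, so it is regular. By Lemma \ref{ndeg}, the adjacent component of $\Omega$ contains a point where $|\bu|\ge c$, with $c$ independent of $\tau$. For small $\tau$ it therefore contains a cap $B_1\cap\{x_2>c'\}$, in which $u_1\not\equiv0$. Since $\bu$ is analytic in $\Omega$, the strong maximum principle gives $u_1>0$ in $\Omega\cap\{x_1>0\}$ near $x^0$.

Translate $x^0$ to the origin. Near it, $\Omega=\{x_2>\varphi(x_1)\}$ with $\varphi$ even and $\varphi(0)=\varphi'(0)=0$. By \eqref{tilt2}, the following holds:
\begin{equation}\label{oned}
\begin{gathered}
\text{if }\Gamma\ni\xi_j\to0\text{ and }s_j\to0,\text{ then every limit of }\bu_{\xi_j,s_j}\text{ depends}\\
\text{only on }x_2\text{ and vanishes exactly on }\{x_2\le0\}.
\end{gathered}
\end{equation}
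For $\xi_j=0$ the first component of the limit is odd in $x_1$, hence zero. So $\bu_r\to\bh$ as $r\to0$.

Suppose, for a contradiction, that $|\varphi(x_1)|\le C|x_1|^{1+a}$ with $\alpha_*<a<1$. Fix $b\in(\beta,\frac32)$ such that $a_0:=(b-1)/(2-b)<a$.

\textbf{Step 2:} \emph{Barriers.} The functions $\sin^\beta t$ on $(0,\pi)$ and $\sin^\beta t\cos t$ on $(0,\pi/2)$ are Dirichlet eigenfunctions of $-\partial_t^2+2\kappa/\sin^2t$. Their eigenvalues are $\beta^2$ and $(\beta+1)^2$. Cutting them off near the endpoints, we find $\vartheta>0$ such that the first Dirichlet eigenvalue of
$$-\partial_t^2+2\kappa(1+\vartheta)/\sin^2t$$
is less than $b^2$ on $(\vartheta,\pi-\vartheta)$, and less than $(b+1)^2$ on $(\vartheta,\frac\pi2-\vartheta)$. Let $\phi_1,\phi_2$ be the corresponding positive eigenfunctions, with maximum $1$.

Use polar coordinates $(\varrho,t)$ about a point $\xi$. Wherever
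\begin{equation}\label{lowerU}
|\bu|\ge\frac{\varrho^2\sin^2t}{2(1+\vartheta)},
\end{equation}
the functions $\varrho^{b+1}\phi_2$ and, for $\varrho\ge s$, $(\varrho^b-s^{2b}\varrho^{-b})\phi_1$ are subsolutions of $\Delta v=\kappa v/|\bu|$ in their sectors. Fix $\eta_0>0$ so small that $\sup_{B_1}|\bu_{\xi,s}-\bh|\le\eta_0$ implies \eqref{lowerU} for $\varrho=s$ and $\vartheta\le t\le\pi-\vartheta$.

Comparison with the first barrier at $\xi=0$ gives
$$E(r):=r^{-2}u_1(r,r)\ge cr^{b-1}\qquad\text{for small }r.$$
Also $E(r)\to0$. The first component of $\bu_r$ solves a linear equation whose potential is locally bounded in the upper half-plane, uniformly for small $r$. By Harnack's inequality, it is comparable to $E(r)$ on compact subsets of the open first quadrant. By the boundary Harnack inequality along $\{x_1=0\}$ and oddness, its modulus is at most $CE(r)$ on compact subsets of the upper half-plane.

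\textbf{Step 3:} \emph{The layer.} Let
$$\mu=\chi_\Omega-\Delta u_2=\Big(1-\frac{u_2}{|\bu|}\Big)\chi_\Omega\ge0.$$
We claim that for small $r$,
\begin{equation}\label{layer}
\int_{B_r}\mu\ge cr^2E(r)^{1/(2-b)}.
\end{equation}
Let $\xi=(\xi_1,\varphi(\xi_1))$ with $r/4\le\xi_1\le r/2$. Let $s_\xi$ be the infimum of all $s$ such that $\sup_{B_1}|\bu_{\xi,s'}-\bh|\le\eta_0$ for every $s'\in[s,r/8]$. Since $\bu_r\to\bh$, we have $s_\xi=o(r)$ uniformly in $\xi$.

For $s_\xi<s<r/16$, compare $u_1$ with the second barrier in the sector $s<\varrho<r/8$. This gives
$$u_1\ge cE(r)r^{2-b}(\varrho^b-s^{2b}\varrho^{-b})\phi_1.$$
At $\varrho=2s$ we have $u_1\le Cs^2$, by Proposition \ref{growth}. Therefore
$$s_\xi\ge crE(r)^{1/(2-b)}>0,\qquad\text{and}\qquad\sup_{B_1}|\bu_{\xi,s_\xi}-\bh|=\eta_0.$$

It follows that $\int_{B_{s_\xi}(\xi)}\mu\ge cs_\xi^2$. Otherwise \eqref{oned} would produce a limit which is a non-negative multiple of $\be^2$ at each point of $B_1$. It would equal $\bh$ there, and yet be at distance $\eta_0$ from $\bh$. By Vitali's lemma we can select disjoint balls $B_{s_\xi}(\xi)\subset B_r$ whose radii add up to at least $cr$. Summing over them gives \eqref{layer}.

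\textbf{Step 4:} \emph{The contradiction.} Let $z=\frac12(x_2)_+^2-u_2$ and $I(r)=r^{-4}\int_{B_{2r}}|z|$. Then $I(r)\to0$, and
$$\Delta z=\mu+(\chi_{\{x_2>0\}}-\chi_\Omega).$$
By our assumption on $\varphi$, the last term has norm at most $Cr^{2+a}$ in $L^1(B_r)$. This is negligible compared with \eqref{layer}, because $E(r)^{1/(2-b)}\ge cr^{a_0}$. Testing with a cut-off function, we obtain for some $r_*>0$ and all $r\le r_*$
\begin{equation}\label{Ibound}
\int_{B_r}|\Delta z|\le Cr^2I(r),\qquad I(r)\ge cE(r)^{1/(2-b)}\ge cr^{a_0}.
\end{equation}

Let $r_j$ maximise $I(r)/\max(r,1/j)^a$ over $(0,r_*]$. The maximum tends to infinity, so $r_j\to0$. Moreover $I(sr_j)\le\max(1,s^a)I(r_j)$ whenever $sr_j\le r_*$. The functions $z_j(y)=z(r_jy)/(r_j^2I(r_j))$ thus satisfy
$$\int_{B_2}|z_j|=1,\qquad\int_{B_{2s}}|z_j|\le s^4\max(1,s^a).$$
By \eqref{Ibound}, $\Delta z_j$ is locally bounded in $L^1$. So a subsequence converges in $L^1_{\rm loc}$ to some $z_\infty\ne0$, which is even in $x_1$ and vanishes for $x_2<0$.

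On compact subsets of the upper half-plane, Step 2 and the bound $\mu\le u_1^2/|\bu|^2$ give
$$|\Delta z_j|\le CE(r_j)^2/I(r_j)\le CE(r_j)^{2-1/(2-b)}\to0,$$
since $b<\frac32$. Hence $\Delta z_\infty$ is a measure supported on $\{x_2=0\}$, and $z_\infty(x_1,x_2)-z_\infty(x_1,-x_2)$ is harmonic in $\R^2$. By the growth bounds at zero and at infinity, it is a homogeneous quadratic polynomial. It is odd in $x_2$ and even in $x_1$, so it vanishes. Then $z_\infty=0$, a contradiction.
\end{proof}

We do not know whether $\alpha_*$ is the optimal exponent for \eqref{diff}, nor whether blow-ups are unique at the points of $\Sigma$.

\section{Appendix}

We state the three results from the literature used in Sections \ref{sec:hom} and \ref{sec:reg}. The first follows from symmetrisation on the sphere \cite{Sp} and its case of equality \cite{BZ}.

\begin{thm}\label{fk}
Let $V\in W^{1,2}(\partial B_1)$ be non-negative and non-zero, and suppose that it vanishes on a set of at least half the measure of the sphere. Then $\int|\nabla_{\partial B_1}V|^2\ge(n-1)\int V^2$. Equality holds only if $V$ is a multiple of $(x\cdot e)_+$ for some unit vector $e$.
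\end{thm}

In the next two statements $1\le k\le n-1$.

\begin{thm}[Discrete Reifenberg theorem, \cite{NV}]\label{nv}
There are $\delta_n>0$ and $D_n\ge1$ with the following property. Let $B_t(x_i)\subset B_2$ be disjoint balls, and let $\mu=\sum t^k\delta_{x_i}$. If
$$\int_{B_R(z)}\int_0^R\cD_\mu(x,r)\frac{dr}r\,d\mu(x)\le\delta_nR^k$$
for every ball $B_R(z)\subset B_2$, then $\mu(B_1)\le D_n$.
\end{thm}

\begin{thm}[\cite{AT}]\label{at}
Let $E\subset\R^n$ be compact with $\cH^k(E)<\infty$, and let $\mu$ be the restriction of $\cH^k$ to $E$. If $\int_0^1\cD_\mu(x,r)\,dr/r<\infty$ for $\mu$-a.e.\ $x$, then $E$ is $k$-rectifiable.
\end{thm}

\begin{thebibliography}{99}

\bibitem{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, Variational problems with two phases and their free boundaries, \emph{Trans. Amer. Math. Soc.} 282 (1984), 431--461.

\bibitem{ALS} J. Andersson, E. Lindgren and H. Shahgholian, Optimal regularity for the no-sign obstacle problem, \emph{Comm. Pure Appl. Math.} 66 (2013), 245--262.

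\bibitem{ASUW} J. Andersson, H. Shahgholian, N. N. Uraltseva and G. S. Weiss, Equilibrium points of a singular cooperative system with free boundary, \emph{Adv. Math.} 280 (2015), 743--771.

\bibitem{AT} J. Azzam and X. Tolsa, Characterization of $n$-rectifiability in terms of Jones' square function: Part II, \emph{Geom. Funct. Anal.} 25 (2015), 1371--1412.

\bibitem{BZ} J. E. Brothers and W. P. Ziemer, Minimal rearrangements of Sobolev functions, \emph{J. Reine Angew. Math.} 384 (1988), 153--179.

\bibitem{C77} L. A. Caffarelli, The regularity of free boundaries in higher dimensions, \emph{Acta Math.} 139 (1977), 155--184.

\bibitem{C93} L. A. Caffarelli, A monotonicity formula for heat functions in disjoint domains, in \emph{Boundary value problems for partial differential equations and applications}, Masson, Paris, 1993, 53--60.

\bibitem{C98} L. A. Caffarelli, The obstacle problem revisited, \emph{J. Fourier Anal. Appl.} 4 (1998), 383--402.

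\bibitem{DMSV} C. De Lellis, A. Marchese, E. Spadaro and D. Valtorta, Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps, \emph{Comment. Math. Helv.} 93 (2018), 737--779.

\bibitem{DJS} D. De Silva, S. Jeon and H. Shahgholian, Almost minimizers for a singular system with free boundary, arXiv:2112.00676.

\bibitem{DTW} L. Du, X. Tang and C. Wang, Optimal regularity of solutions to a singular cooperative system, arXiv:2609.13604.

\bibitem{DZ} L. Du and Y. Zhou, Regularity of the free boundary for a semilinear vector-valued minimization problem, arXiv:2403.01822.

\bibitem{FK} M. Fotouhi and H. Koch, Higher regularity of the free boundary in a semilinear system, arXiv:2212.13321.

\bibitem{FSW} M. Fotouhi, H. Shahgholian and G. S. Weiss, A free boundary problem for an elliptic system, \emph{J. Differential Equations} 284 (2021), 126--155.

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 4 (1977), 373--391.

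\bibitem{NV} A. Naber and D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, \emph{Ann. of Math. (2)} 185 (2017), 131--227.

\bibitem{Sch} C. Schoof, A variational approach to ice stream flow, \emph{J. Fluid Mech.} 556 (2006), 227--251.

\bibitem{Sp} E. Sperner, Zur Symmetrisierung von Funktionen auf Sph\"aren, \emph{Math. Z.} 134 (1973), 317--327.

\bibitem{W} G. S. Weiss, A homogeneity improvement approach to the obstacle problem, \emph{Invent. Math.} 138 (1999), 23--50.

\end{thebibliography}

\end{document}
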